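\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\id}{\mathrm{I}}
\newcommand{\SL}{\mathrm{SL}_2\bbC}
\newcommand{\PGL}{\mathrm{PGL}_2\bbC}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Prescribed Delaunay forces]{The $k$-noid monodromy problem, and constant mean curvature surfaces with prescribed Delaunay forces}
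\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, apart from borderline cases, which weights in the nonresonant range occur at the ends of a complete immersed constant mean curvature surface in $\bbR^3$ of genus $g$ with $k\ge3$ Delaunay ends. In positive genus the balancing formula is the only obstruction, and the weights and axis directions can be prescribed exactly. In genus zero the only further obstruction is pointwise unitarizability of the monodromy on the unit circle. No smallness or symmetry is assumed.
\end{abstract}

\maketitle

\section*{Introduction}

A Delaunay end of a surface of constant mean curvature (CMC) $1$ in $\bbR^3$ has a weight $w$ and an axis direction $\be$. We normalize $w$ to be $1$ for the cylinder, between $0$ and $1$ for the other unduloids, and negative for nodoids. The ends of a complete surface satisfy the balancing formula $\sum w_j\be_j=0$ \cite{KKS}. This paper treats the converse problem, for every genus $g$, every number $k\ge3$ of ends, and all weights in the nonresonant range $-3<w<1$ (Theorem~\ref{thm:main}).

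For $g\ge1$, every balanced system whose directions are not all parallel is realized exactly by a complete immersed surface. For $g=0$ there is one more obstruction. At each point of the unit circle in the spectral plane, the monodromies of the ends must satisfy the spherical polygon inequalities of Biswas \cite{Bis}. We prove that the strict inequalities are sufficient, and that they allow an open dense set of balanced directions. For example, a genus-zero surface with $k$ ends of equal weight $w$ exists for every $w$ in the range if $k$ is even, and for $|1-\sqrt{1-w}|<1-1/k$ if $k$ is odd. The latter bound cannot be raised.

The case $g=0$, $k=3$ is the trinoid theorem of Schmitt, Kilian, Kobayashi and Rossman \cite{SKKR} (see also \cite{DW}), who left $k\ge4$ open. Rossman and Schmitt \cite{RS} simplified its proof, and constructed dihedrally symmetric $k$-noids with $|1-\sqrt{1-w}|<2/k$. These arguments use the fact that an irreducible triple of matrices with product $\id$ is determined by its traces. For four or more ends there are accessory parameters, which must be found as functions of the spectral parameter. Traizet \cite{Tr1,Tr2} found them for small weights, and Bobenko, Heller and Schmitt \cite{BHS} computed them numerically in symmetric cases.

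Other methods have their own restrictions. The constructions of Kapouleas \cite{Kap} and of Mazzeo and Pacard \cite{MP} need small weights. Conjugate surface methods reach large weights, but require mirror symmetry \cite{GB}. In particular the classification of Gro{\ss}e-Brauckmann, Kusner and Sullivan \cite{GKS} covers Alexandrov embedded surfaces of genus zero with coplanar ends. Kusner \cite{Kus} pointed to the Biswas inequalities when asking which necksizes occur in general. For minimal surfaces of genus zero, the analogous inverse flux problem was solved for generic data by Kato, Umehara and Yamada \cite{KUY}.

Our surfaces consist of pairs of pants joined by long necks, as in end-to-end gluing \cite{Rat,JP}. A Delaunay neck has only one shape parameter, whereas the inequalities constrain the trace of its monodromy at every point of the circle. We therefore use necks of high spectral genus. The main point is that their traces can approximate any admissible function, while their period maps are nondegenerate (Proposition~\ref{prop:necks}). This turns pointwise solutions of the inequalities into solutions of the monodromy problem (Theorem~\ref{thm:glue}).

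We borrow two devices. Potentials whose poles and nodes depend on the spectral parameter are due to Traizet. The study of period maps through Whitham deformations and common zeros of two differentials is familiar from finite-gap theory and CMC tori \cite{BK,KSS,CS}.

\section{Monodromy and forces}

\subsection{Preliminaries}

We write $\lambda=e^{i\theta}$ on $\bbS^1$ and put
\[
h=\tfrac14\lambda^{-1}(\lambda-1)^2,
\]
so that $h=-\sin^2(\theta/2)$ on $\bbS^1$. A meromorphic function is \emph{real} if it is real on $\bbS^1$, and a vector field $V\partial_\lambda$ is \emph{real} if it is tangent to $\bbS^1$. For $0<r<1$ let
\[
\cD_r=\{|\lambda|\le r\},\qquad \cC_r=\{|\lambda|=r\},\qquad \cA_r=\{r\le|\lambda|\le1/r\}.
\]
We denote by $\cW(\cD_r)$, $\cW(\cC_r)$, $\cW(\cA_r)$ the Banach algebras of power or Laurent series converging absolutely on these sets. We put $\langle X,Y\rangle=-\frac12\operatorname{tr}XY$ on traceless $2\times2$ matrices, which identifies $\mathfrak{su}_2$ with $\bbR^3$ and $\PGL$ with $\mathrm{SO}_3\bbC$.

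We use the representation of Dorfmeister, Pedit and Wu \cite{DPW} as described in \cite{SKKR,RS}. Let $E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. An \emph{extended frame} $F$ is holomorphic in $\lambda\in\bbC^*$ and unitary on $\bbS^1$. It satisfies $F^{-1}dF=\lambda^{-1}aE\,dz+O(1)$ at $\lambda=0$ with $a\ne0$, and the $(0,1)$-part of this form is upper triangular at $\lambda=0$. Then $\psi=2(\partial_\theta F)F^{-1}|_{\theta=0}$ is a conformal CMC $1$ immersion. It is single-valued if every monodromy of $F$ is $\pm\id+O(\theta^2)$.

The Delaunay surface of weight $w$ has the potential $A\,dz/z$, where
\[
A=\begin{pmatrix}0&a_1\lambda^{-1}+a_2\\a_1\lambda+a_2&0\end{pmatrix},\qquad a_1+a_2=\tfrac12,\quad16a_1a_2=w.
\]
The eigenvalues of $A$ are $\pm\mu_w/2$, with $\mu_w=\sqrt{1+wh}$. Throughout, $w\in(-3,1)\setminus\{0\}$, so $0<\mu_w<2$ on $\bbS^1$. A \emph{Delaunay end} is an annular end smoothly asymptotic to a half-Delaunay surface.

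\begin{theorem}[{\cite[Theorem 5.9]{KRS}}]\label{thm:krs}
Let $\xi=A\,dz/z+O(z^0)\,dz$ be a potential on a punctured disk, holomorphic for $0<|\lambda|\le1$. A solution of $d\Phi=\Phi\xi$ with unitary monodromy induces a Delaunay end of weight $w$.
\end{theorem}

\subsection{Forces}

The map $G=F\cdot(F|_{\theta=0})^{-1}$ satisfies
\begin{equation}\label{eq:assoc}
G^{-1}dG=\tfrac12\bigl(\sin\theta\,d\psi+(1-\cos\theta)*d\psi\bigr)
\end{equation}
for a suitable sign of $*$. Its monodromy along a closed curve is therefore
\begin{equation}\label{eq:force}
\id+h\,\bF+O(\theta^3),\qquad \bF=-\oint(*d\psi+\psi\times d\psi).
\end{equation}
This $\bF$ is the \emph{force} of \cite{KKS}. Around a Delaunay end of weight $w$ which goes to infinity in the direction $\be$, it equals $\frac\pi2w\be$, up to a sign that is the same for all ends. We ignore this sign, since a point reflection of the surface reverses all directions.

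\subsection{The polygon inequalities}

A \emph{trace function} is a function
\[
x=2-h^2q\qquad\text{with $q>0$ and $x>-2$ on $\bbS^1$.}
\]
Its \emph{angle} $\alpha:\bbS^1\to[0,1)$ is given by $x=2\cos\pi\alpha$. We also put $d=(4-x^2)/(4h^2)=q(1-h^2q/4)$. Along a parallel of a Delaunay surface, the monodromy of \eqref{eq:assoc} has the trace function $x_w=-2\cos\pi\mu_w$, with
\[
\alpha_w=|1-\mu_w|,\qquad q_w(1)=(\pi w/2)^2.
\]

Numbers $\alpha_1,\dots,\alpha_k$ satisfy the \emph{polygon inequalities} if
\begin{equation}\label{eq:polygon}
\sum_{j\in J}(1-\alpha_j)+\sum_{j\notin J}\alpha_j\ \ge\ 1\qquad\text{whenever $|J|$ is odd.}
\end{equation}
The following necessary condition is well known.

\begin{proposition}\label{prop:nec}
If a genus-zero CMC surface has $k$ ends, which are Delaunay ends of weights $w_j$, then the $\alpha_{w_j}$ satisfy \eqref{eq:polygon} at each point of $\bbS^1$.
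\end{proposition}

\begin{proof}
The monodromies $M_j\in\mathrm{SU}_2=\bbS^3$ of \eqref{eq:assoc} around the ends have product $\id$. Moving a loop out along an end shows that $\operatorname{tr}M_j=x_{w_j}$. So $M_j$ and $-M_j$ lie at distances $\pi\alpha_{w_j}$ and $\pi(1-\alpha_{w_j})$ from $\id$. Changing the signs of the $M_j$ with $j\in J$ makes the product $-\id$, and \eqref{eq:polygon} is the triangle inequality.
\end{proof}

\subsection{Traceless matrix maps}

\begin{lemma}\label{lem:cyclic}
Let $X$, $X'$ be holomorphic traceless matrix maps on a domain in $\bbC$ with the same determinant, which has only simple zeros. Then they are holomorphically conjugate. If the domain contains $\cA_r$, the conjugating map can be chosen to depend smoothly on $X,X'$ under small perturbations in $\cW(\cA_r)$ that keep the determinants equal.
\end{lemma}

\begin{proof}
The curve $\nu^2=-\det X$ is smooth and has no compact component. Letting $\nu$ act by $X$ makes $\mathcal O^2$ a torsion-free sheaf of rank one on it, hence a trivial line bundle. If $e$ is a generator, then $(e,Xe)$ is everywhere a basis, in which $X$ is a companion matrix. The same $e$ serves for small perturbations of $X$. Now do the same for $X'$.
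\end{proof}

For three trace functions put
\[
\gamma=\frac{x_1x_2-2x_3}{4h^2},\qquad T=d_1d_2-\gamma^2.
\]
Both are regular at $\lambda=1$. The function $h^4T$ is the symmetric expression used in \cite{Gol,RS} to test unitarizability. On $\bbS^1$,
\begin{equation}\label{eq:T}
h^4T=4\sin\pi\bar\alpha\prod_{i=1}^3\sin\pi(\bar\alpha-\alpha_i),\qquad\bar\alpha=\tfrac12(\alpha_1+\alpha_2+\alpha_3).
\end{equation}

\begin{lemma}\label{lem:pants}
Let $x_1,x_2,x_3$ be trace functions holomorphic on $\bbC^*$. Suppose $T\not\equiv0$ and the $d_i$ have no common zero in $\cA_r$. Then there are traceless $X_i$ with entries in $\cW(\cA_r)$ and $\det X_i=d_i$ such that the matrices $M_i=\frac12x_i\id+hX_i\in\SL$ satisfy $M_1M_2M_3=\id$. They can be chosen to depend smoothly on the $q_i$ under small perturbations in $\cW(\cA_r)$.
\end{lemma}

\begin{proof}
It suffices to find $X_1,X_2$ with Gram matrix $\left(\begin{smallmatrix}d_1&\gamma\\\gamma&d_2\end{smallmatrix}\right)$, and to put
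\[
X_3=-\tfrac12\bigl(x_2X_1+x_1X_2+h[X_1,X_2]\bigr).
\]
This Gram matrix is nowhere zero near $\cA_r$, since $d_1=d_2=\gamma=0$ implies $d_3=0$. The Gram map is a submersion from linearly independent pairs in $\bbC^3$ onto nonzero symmetric matrices. Over invertible matrices, $\mathrm{SO}_3\bbC$ acts simply transitively on its fibers.

Choose independent local solutions on a cover of an open annulus containing $\cA_r$, with each zero of $T$ in only one set of the cover. They differ by a holomorphic $\mathrm{SO}_3\bbC$-cocycle, which is trivial by Grauert's theorem \cite{Gra}. This gives a global independent pair. Along it, the derivative of the Gram map is a surjection of holomorphic vector bundles on an open annulus, so it has a holomorphic right inverse. The implicit function theorem gives the last assertion.
\end{proof}

\section{Necks}\label{sec:necks}

Laurent polynomials approximate any trace function on $\bbS^1$, but they have the wrong singularity at $\lambda=0$. We first study their period maps, and then correct the singularity. In this section a prime denotes $d/d\lambda$.

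\subsection{Spectral data}

\begin{definition}
Let $N\ge5$ be odd. A \emph{polynomial trace} is a trace function $x$ which is a Laurent polynomial of exact degree $N$, such that all zeros of $x^2-4$ and of $x'$ in $\bbC^*\setminus\{1\}$ are simple. With $n=2N-3$, the function $x^2-4$ has $n+1$ zeros $b_0,\dots,b_n$ in $|\lambda|<1$. The derivative $x'$ has $n$ zeros in $\bbC^*\setminus\{1\}$, the \emph{critical points}. Near $0$ we write $x=\zeta^N+\zeta^{-N}$, where $\zeta$ has a simple pole.
\end{definition}

The conditions of simplicity hold for generic real $q$ of degree $N-2$, by Bertini's theorem.

\begin{definition}
A \emph{capped trace} of radius $r$ is a trace function $x$, holomorphic on $\bbC^*$, with the following properties.
\begin{enumerate}
\item On $\cD_r$ we have $x=-2\cos\pi m$, where $m^2=f/\lambda$, $f$ is holomorphic, and neither $f$ nor $(m^2)'$ has zeros.
\item The zeros of $x^2-4$ in $\cA_r\setminus\{1\}$ are simple and do not lie on $\cC_r$. Those in $|\lambda|<1$ are denoted $b_1,\dots,b_n$, with $n\ge2$, and we put $b_0=0$.
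\item $x'$ has exactly $n$ zeros in $\cA_r\setminus\{1\}$, all simple. These are the \emph{critical points}.
\end{enumerate}
\end{definition}

In both cases let $S$ be the double cover of the closed unit disk branched at $b_0,\dots,b_n$. Even and odd refer to its sheet involution $\sigma$. Write $x=e^\varphi+e^{-\varphi}$. Then $d\varphi$ is an odd meromorphic differential on $S$, imaginary along $\partial S$. Its poles lie over $0$. Its zeros are simple and lie over $1$ and over the critical points.

For $\kappa\in\bbC$ the Dirichlet problem gives a multivalued function $\tau=\tau^\kappa$ on $S$, holomorphic except over $0$, whose real part is single-valued, odd, and zero on $\partial S$. We prescribe its singular part to be $\kappa\zeta$ at one of the two points over $0$ in the polynomial case, and $\kappa m$ in the capped case.

Take the branch of $\tau$ that is odd near $b_0$, and continue it along fixed disjoint arcs from $b_0$ to $b_1,\dots,b_n$ and $1$. In the capped case the arcs are to meet $\cD_r$ in radii. Put
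\[
p_i=\Im\tau(b_i),\qquad y=\Im\tau(1),\qquad y_\theta=\partial_\theta\Im\tau(1),
\]
and $p=(p_1,\dots,p_n)$. Continuation around $b_i$ takes $\tau$ to $2ip_i-\tau$.

The pair $(x,\kappa)$ is a polynomial or capped \emph{neck}. A capped neck is \emph{long} if $\Re(\tau/m)<0$ on $\cD_r$.

\begin{lemma}\label{lem:tangent}
Polynomial traces of a given degree, and capped traces near a given one, form $n$-manifolds. The tangent vectors are $\dot x=Vx'$, where $V$ is a real rational vector field that vanishes at $0,1,\infty$ and has at most simple poles at the critical points. At a capped trace, the map
\[
(q,f)\mapsto x+2\cos\pi m\in\cW(\cC_r),\qquad q\in\cW(\cA_r)\text{ real},\quad f\in\cW(\cD_r),
\]
is a submersion.
\end{lemma}

\begin{proof}
The fields $V$ are the real sections of a line bundle of degree $n-1$ on the sphere, so they form a space of dimension $n$. In the polynomial case $\dot x/x'$ is such a field, and the real $q$ also form a space of dimension $n$.

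In the capped case, the derivative of the map, divided by $x'$, is $\dot x/x'-\dot m/m'$. The first term is an arbitrary real section of the line bundle over $\cA_r$, and the second is an arbitrary section over $\cD_r$. So the derivative is the real part of the \v Cech differential for the cover of the sphere by $\cA_r$, $\cD_r$ and the reflection of $\cD_r$. It is onto because the first cohomology vanishes, and its kernel is the space of real global sections.
\end{proof}

\subsection{Whitham deformations}

The even function $\Pi=\varphi'\tau'$ extends by reflection to a rational function of $\lambda$. A neck is \emph{regular} if $\tau'\ne0$ at every critical point in the closed unit disk. In that case put
\[
\Theta=\sum_\beta\frac1{\beta^3\,\Pi'(\beta)},
\]
summed over all $n$ critical points. A regular neck has \emph{type I} if $y_\theta=0$, and \emph{type II} if $\Theta\ne0$.

To a tangent vector $(V,\dot\kappa)$ we attach the function
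\[
D=\dot\tau-V\tau',
\]
where $\dot\tau$ is taken at fixed $\lambda$. Since $\dot b_i=-V(b_i)$, the function $D$ is regular at $b_1,\dots,b_n$, with values $i\dot p_i$, and it is odd near $b_0$. Its singular part over $0$ is that of $\tau^{\dot\kappa}$. Its only other singularities are at most simple poles over the critical points. Its real part is single-valued and odd, and vanishes on $\partial S$.

\begin{lemma}\label{lem:whitham}
On the $(n+2)$-manifold of polynomial or capped necks, $(p,y,y_\theta)$ are local coordinates at a neck of type I, and $(p,y,q(1))$ are local coordinates at a neck of type II.
\end{lemma}

\begin{proof}
Let $(V,\dot\kappa)$ be in the kernel of the differential. Since $\dot p=0$, the function $D$ is single-valued and odd. So $D\,d\varphi$ descends to a holomorphic form on the punctured disk. It is real along $\bbS^1$ and has at most a double pole at $0$. By reflection,
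\[
D\,d\varphi=c(\lambda)\,\lambda^{-2}d\lambda
\]
for a polynomial $c$ of degree at most $2$.

It suffices to show $c=0$. Then $D=0$, so $\dot\kappa=0$. Also $V=\dot\tau/\tau'$ is regular at the critical points, and a holomorphic vector field with three zeros vanishes.

For type I, both $\dot\tau$ and $V\tau'$ vanish to second order at $1$. So $c$ has a triple zero there, and $c=0$.

For type II we have $D(1)=0$, so $c=c_0(\lambda-1)^2$. The condition $\dot q(1)=0$ gives $V$ a double zero at $1$. Hence the form $V\lambda^{-1}(\lambda-1)^{-2}d\lambda$ has poles only at the critical points. As $V=\dot\tau/\tau'-c/(\lambda^2\Pi)$, the sum of its residues is $-c_0\Theta$. Thus $c_0=0$.
\end{proof}

\subsection{Generic polynomial necks}

We say that $\kappa$ \emph{kills} a point $\beta$ of the closed unit disk if $(\tau^\kappa)'(\beta)=0$. These $\kappa$ form a real subspace of $\bbC$. It is nonzero if $\beta\in\bbS^1$, because $d\tau$ is imaginary along $\partial S$.

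\begin{lemma}\label{lem:generic}
A dense set of polynomial traces of degree $N$ has the following properties.
\begin{enumerate}
\item Neither $1$ nor any critical point is killed by all $\kappa$.
\item Let $\beta_0\in\bbS^1$ be $1$ or a critical point. If $\kappa\ne0$ kills $\beta_0$, then it kills no critical point $\beta\ne\beta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally these are finitely many open conditions, so it suffices to show that none fails on an open set. We discard the nowhere dense set where $x(1/\lambda)\equiv x(\lambda)$.

Fix a critical point $\beta$. Choose locally a smooth vector field on the manifold of traces whose value $V\ne0$ has poles only at $\beta$ and $1/\bar\beta$. Let $x_\epsilon$ be an integral curve, and suppose that $\kappa_\epsilon\ne0$ kills $\beta$ for all $\epsilon$. Then $D$ has no pole over $\beta$, so uniqueness in the Dirichlet problem gives
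\begin{equation}\label{eq:rauch}
dD=d\tau^{\dot\kappa}.
\end{equation}

\emph{We claim that $\kappa_\epsilon$ is not constant.} Suppose it is. By \eqref{eq:rauch} the rational function $U=\tau'/\varphi'$ satisfies $\dot U=VU'$. So away from the poles of $V$, both $x$ and $U$ are constant along the flow of $-V$.

Let $\iota$ be the local involution at $\beta$ with $x\circ\iota=x$. As $U$ is holomorphic at $\beta$, we can write $(U-U\circ\iota)^2=g_\epsilon(x)$. Here $g_\epsilon$ is holomorphic on a fixed small disk and vanishes at the critical value of $x_\epsilon$. The flow shows that $g_\epsilon$ is independent of $\epsilon$ near the boundary of the disk, hence everywhere. But the critical value moves with velocity $(Vx')(\beta)\ne0$. So $g_\epsilon=0$ and $U\circ\iota=U$.

By L\"uroth's theorem $\bbC(x,U)=\bbC(z)$ for a rational function $z$, and $\deg z\ge2$ because $z\circ\iota=z$. The fiber of $z$ through $0$ consists of poles of $x$, so it lies in $\{0,\infty\}$. It is unramified, since $U$ has simple poles at $0$ and $\infty$. Hence $\deg z=2$, and the deck involution exchanges $0$ and $\infty$. It fixes $1$, the only multiple zero of $x-2$. Thus $x(1/\lambda)=x(\lambda)$, which was excluded. This proves the claim.

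The claim gives (i) for critical points.

Suppose that all $\kappa$ kill $1$ on an open set of traces. By what was just shown, some trace in this set has a $\kappa$ that kills no critical point. That neck has type I, yet $y_\theta$ vanishes identically near it. This contradicts Lemma~\ref{lem:whitham}, and completes (i).

Finally suppose that, on an open set where (i) holds, the line of those $\kappa$ that kill $\beta_0$ also kills $\beta$. Choose $\kappa_\epsilon\neq0$ in this line along an integral curve as above. The point $\beta_0$ moves with velocity $-V(\beta_0)$, so differentiating $\tau'(\beta_0)=0$ gives $D'(\beta_0)=0$. By \eqref{eq:rauch}, $\dot\kappa$ kills $\beta_0$, so $\dot\kappa\in\bbR\kappa$. After rescaling, $\kappa_\epsilon$ is constant, contrary to the claim.
\end{proof}

\subsection{Capping}

For large $R$ put
\[
\eta=(\log R)^{-3},\qquad\delta=R^{-1}\log R,\qquad\mathcal I_R=[(1-2\eta)/R,\ (1-\eta)/R].
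\]

\begin{lemma}\label{lem:cap}
Let $(x,\kappa)$ be a regular polynomial neck. For all large $R$ there is a regular long capped neck, whose radius may be any $r\in\mathcal I_R$, such that its $q|_{\bbS^1}$, $y_\theta$ and $\Theta$ converge to those of $(x,\kappa)$ as $R\to\infty$. Locally in $(x,\kappa)$, the construction is continuous and the convergence is uniform.
\end{lemma}

\begin{proof}
\emph{The trace.} Define $Z\in\bbC$ by $|Z|=R\lim_{\lambda\to0}|\lambda\zeta|$ and $iZ\kappa>0$. Let $K=N\log4Z$, with $\Im K$ bounded. Put
\begin{equation}\label{eq:cap}
s^2=1-\frac\zeta Z,\qquad e^{\varphi_R}=\Bigl(\frac{1-s}{1+s}\Bigr)^Ne^{Ks}=\zeta^N\Bigl(\frac2{1+s}\Bigr)^{2N}e^{K(s-1)}.
\end{equation}
Changing the sign of $s$ inverts $e^{\varphi_R}$, so $2\cosh\varphi_R$ is holomorphic in $\zeta\ne0$. On compact sets in $\zeta$, the branch with $s\approx1$ has $e^{\varphi_R}=\zeta^N(1+O(\delta))$.

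Fix $\zeta_0>1$ so large that $\zeta$ is a coordinate on the \emph{cap} $|\zeta|\ge\zeta_0$. Replace $x$ by $2\cosh\varphi_R$ on $|\zeta|\ge2\zeta_0$. On the \emph{collar} $\zeta_0\le|\zeta|\le2\zeta_0$ use $\tilde\zeta^N+\tilde\zeta^{-N}$, where $\tilde\zeta$ interpolates between $\zeta$ and $e^{\varphi_R/N}$ by a fixed cutoff. Make the reflected change near $\infty$.

The resulting function is holomorphic for a Beltrami coefficient of size $O(\delta)$, supported in the two collars. Let $W$ be the solution of the Beltrami equation fixing $0,1,\infty$ \cite{AB}. It commutes with reflection in $\bbS^1$. It satisfies $W=\lambda(1+O(\delta))$ on compact subsets of $\bbC^*$, and hence everywhere by the maximum principle. Composing with $W^{-1}$ gives a trace function $x_R$, holomorphic on $\bbC^*$, and $x_R\to x$ locally uniformly. Outside the two caps, the branch points and critical points are thus small perturbations of those of $x$.

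\emph{Branch points in the cap.} We show that $s=0$ is the only solution of $e^{\varphi_R}=\pm1$ in the cap with $|1-s^2|\le1+3\eta$. We may assume $\Re s\ge0$.

If $|s|\le\frac12$, then $\varphi_R=s(K+O(1))$. A nonzero solution has $s=\pi ij/(K+O(1))$ with $j\in\bbZ\setminus\{0\}$, and so $|1-s^2|\ge1+|K|^{-2}>1+3\eta$.

If $|s|\ge\frac12$, then $\Re s$ is bounded below by a positive constant, and $|e^{\varphi_R}|>1$. This follows from the first formula in \eqref{eq:cap} when $|\zeta|\ge|Z|/|K|^2$, and from the second otherwise.

Since $\delta=o(\eta)$, for $r\in\mathcal I_R$ we have $|1-s^2|\ge1+\eta/2$ on $\cD_r$, and $|1-s^2|\le1+3\eta$ on the rest of the cap. Moreover
\[
\frac{d\varphi_R}{ds}=K-\frac{2N}{1-s^2}
\]
vanishes only at $\zeta_1=2NZ/K$. So the cap contributes one simple branch point and one simple critical point, both outside $\cD_r$. Conditions (ii) and (iii) for a capped trace follow, with $n=2N-1$.

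On $\cD_r$ we have $s\notin[-1,1]$. Define the odd function $m$ by
\[
\pi im=Ks+N\log\frac{s-1}{s+1},
\]
with the principal logarithm. As $N$ is odd, $x_R=-2\cos\pi m$. For $\Im s\ge0$,
\[
\pi im/s=K+\pi iN/s+O(1).
\]
When $s$ is small, $|1-s^2|>1$ forces $|\arg(i/s)|\le\pi/3$. Hence for large $R$,
\begin{equation}\label{eq:sector}
m\ne0\quad\text{and}\quad|\arg(\pi im/s)|\le\pi/3\qquad\text{on $\cD_r$.}
\end{equation}
This gives condition (i).

\emph{The function $\tau$.} On the cap write $\tau^\kappa=\kappa\zeta+\tau_0(\zeta)$ with $\tau_0$ bounded, and put $\tilde\tau=s(\tau_0-2Z\kappa)$. On the collar,
\[
\tilde\tau=\tau^\kappa-2Z\kappa+O(1/R)\qquad(s\approx1),
\]
and $Z\kappa$ is imaginary. So $\Re\tilde\tau$ and $\Re\tau^\kappa$ can be patched to an odd function on the new double cover. Away from the pole, its Laplacian is $O(\delta)$ and is supported over the collar.

Correct this function to a harmonic one with zero boundary values. The energy estimate, the Poincar\'e inequality on the fixed part of $S$, and elliptic regularity show that the correction is $O(\delta)$ there, with all derivatives. By the maximum principle it is $O(\delta)$ over the cap too.

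We obtain the function $\tau_R$ of a capped neck, with $d\tau_R\to d\tau^\kappa$ outside the cap. On $\cD_r$ we have $\tau_R=\tilde\tau+O(\delta)$ and $|s|^2\ge\eta/2$, so
\[
\tau_R/m=-2\pi iZ\kappa\,\frac{s}{\pi im}\,(1+o(1)).
\]
By \eqref{eq:sector} the neck is long.

At $\zeta_1$ we have $\zeta\partial_\zeta\tau_R\sim\kappa\zeta_1\to\infty$ and $(\zeta\partial_\zeta)^2\varphi_R\to-N$. So the neck is regular, and the two new terms of $\Theta$ tend to $0$.
\end{proof}

\begin{proposition}\label{prop:necks}
Let $q^0$ be continuous on $\bbS^1$, with $q^0>0$ and $h^2q^0<4$, and let $\epsilon>0$. There is a nonempty open interval $J$ within distance $\epsilon$ of $q^0(1)$ such that, for all large $R$, there exist
\begin{enumerate}
\item a long capped neck of type I;
\item for each $c\in J$, a long capped neck of type II with $q(1)=c$.
\end{enumerate}
These necks satisfy $|q-q^0|<\epsilon$ on $\bbS^1$, and their radius may be any $r\in\mathcal I_R$.
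\end{proposition}

\begin{proof}
Choose a polynomial trace as in Lemma~\ref{lem:generic} with $|q-q^0|<\epsilon/2$.

Let $\kappa_0\ne0$ kill $1$. For small $\vartheta$ the necks $(x,\kappa_0e^{i\vartheta})$ are regular, and $y_\theta$ changes sign at $\vartheta=0$. Lemma~\ref{lem:cap} and the intermediate value theorem give (i).

Let $\beta_0$ be a minimum point of $x$ on $\bbS^1$, and let $\kappa_1\ne0$ kill $\beta_0$. As $\kappa\to\kappa_1$ off the line $\bbR\kappa_1$, the neck is regular, the term of $\Theta$ at $\beta_0$ is unbounded, and the other terms are bounded. So some $(x,\kappa)$ has type II. This persists when $q$ is multiplied by a constant near $1$. Applying Lemma~\ref{lem:cap} and the intermediate value theorem to this family gives (ii).
\end{proof}

\section{Plumbed potentials}

\subsection{The potential}

Let $\Gamma$ be a connected trivalent graph with $k$ legs and first Betti number $g$, in which no edge joins a vertex to itself. We write $j$ for a leg, $a$ for an edge, and $e$ for either. For each vertex take a Riemann sphere with three marked points. At these points choose M\"obius coordinates whose disks $|z|\le2$ are disjoint.

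For small $t=(t_a)$, plumb the two coordinates $z,\tilde z$ of each edge $a$ by $z\tilde z=t_a$, and remove the marked points of the legs. The result $\Sigma_t$ has genus $g$, $k$ punctures, and an atlas with M\"obius transition maps.

There are unique holomorphic quadratic differentials $Q_e(t)$ on $\Sigma_t$, with at most double poles at the punctures, whose Laurent coefficient of $dz^2/z^2$ is $1$ on $e$ and $0$ on every other edge or leg. They depend holomorphically on $t$, also at $t=0$. Indeed, at $t=0$ they are the evident basis on the nodal curve, and these spaces of differentials form a holomorphic vector bundle (see \cite{HK}).

Given exponents $m_e$, put
\begin{equation}\label{eq:xi}
Q\,dz^2=\sum_e\frac{m_e^2-1}4\,Q_e(t),\qquad\xi=\begin{pmatrix}0&\lambda^{-1}\\\lambda Q&0\end{pmatrix}dz.
\end{equation}
The rows of a solution of $d\Phi=\Phi\xi$ are $(\lambda\phi_z,\phi)$, where $\phi_{zz}=Q\phi$. A change of chart acts, up to sign, by a gauge which is holomorphic and diagonal at $\lambda=0$. Thus \eqref{eq:xi} has a monodromy $\chi$ in $\PGL$. On each pair of pants it has a natural lift to $\SL$.

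We always take $m_j=\mu_{w_j}$ on the legs. On the edges we take
\begin{equation}\label{eq:unknown}
m_a^2=f_a(\lambda)/\lambda,\qquad t_a=\exp\ell_a(\lambda),
\end{equation}
with $f_a,\ell_a\in\cW(\cD_r)$. The logarithms $\ell_a$ fix a marking of $\Sigma_t$, and $\chi$ is holomorphic for $0<|\lambda|<r$.

\subsection{Monodromy across a neck}

\begin{lemma}\label{lem:floquet}
Let the exponents range near values with $m_a\notin\bbZ$, and let $t$ be small. There is a holomorphic function $\tilde m_a$ of the exponents and of $t$, odd in $m_a$ and equal to $m_a$ at $t=0$, such that the monodromy around the edge $a$ has trace $-2\cos\pi\tilde m_a$. This monodromy has eigenbases near $|z|=1$ and near $|\tilde z|=1$ that depend holomorphically on the data, also at $t=0$. The transition between them is projectively $\operatorname{diag}(t_a^{\tilde m_a},1)$.
\end{lemma}

\begin{proof}
On the neck, $z^2Q=\frac14(m_a^2-1)+B_1(z)+B_2(\tilde z)$, where $B_1,B_2$ vanish at $0$ and are holomorphic in the data. We seek $\phi=z^{(1+\tilde m)/2}P$ with $P=1+P_1(z)+P_2(\tilde z)$ and $P_i(0)=0$. With $\partial=z\partial_z=-\tilde z\partial_{\tilde z}$, the equation is
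\[
\partial^2P+\tilde m\,\partial P+\tfrac14(\tilde m^2-m_a^2)P=(B_1+B_2)P.
\]
We work with power series for which $\partial^2P_i$ is absolutely summable. Products are reduced by $z\tilde z=t_a$, so they depend holomorphically on $t_a$.

At $t=0$ the Frobenius series give a solution with $\tilde m=m_a$. The linearization in $(\tilde m,P_1,P_2)$ is a compact perturbation of an isomorphism. It is triangular, with nonzero diagonal entries $m_a/2$ and $i(i\pm m_a)$, $i=1,2,\dots$, so it is invertible. The implicit function theorem gives a solution $\phi_+$ for small $t$.

Replacing $m_a$ by $-m_a$ gives $\phi_-$, whose exponent is $-\tilde m_a$ since the monodromy has determinant $1$. In the coordinate $\tilde z$ the solutions $z^{(1\pm\tilde m_a)/2}P_\pm$ become $t_a^{\pm\tilde m_a/2}\tilde z^{(1\mp\tilde m_a)/2}P_\pm$, up to a common factor.
\end{proof}

\subsection{From monodromy to immersion}

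The potential \eqref{eq:xi} is defined only for small $\lambda$. It is enough that its monodromy extends.

\begin{proposition}\label{prop:immersion}
Suppose there is an $\SL$-valued map $C$, holomorphic near $\lambda=0$, such that $C\chi C^{-1}$ extends holomorphically to $0<|\lambda|\le1$, is unitary on $\bbS^1$, and is $\id+O(\theta^2)$. Then $\Sigma_{t(0)}$ has a conformal CMC $1$ immersion with this monodromy, whose ends are Delaunay ends of weights $w_j$.
\end{proposition}

\begin{proof}
For small $\lambda$, identify $\Sigma_{t(0)}$ with $\Sigma_{t(\lambda)}$ by the identity off the necks, and by
\[
z\mapsto z\exp\bigl(\varrho(|z|)(\ell_a(\lambda)-\ell_a(0))\bigr)
\]
on them, where $\varrho$ is a cutoff. The pullback of $\xi$ is flat and equals $\lambda^{-1}E\,dz+O(1)$. Its $(0,1)$-part is upper triangular at $\lambda=0$.

Take the Iwasawa decomposition $C\Phi=FB$ on a small circle $\cC_{r'}$ (see \cite{SKKR}). The formula $F^{-1}dF=B\xi B^{-1}-dB\,B^{-1}$ shows that $F$ is an extended frame. By uniqueness of the decomposition its monodromy is $C\chi C^{-1}$, and changes of chart multiply it by diagonal matrices independent of $\lambda$. So the immersion is well defined.

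It remains to bring each end into the form of Theorem~\ref{thm:krs}. Near the puncture $j$ put $\mu=\mu_{w_j}$ and $\Psi_0=C\Phi\operatorname{diag}(z^{1/2},z^{-1/2})$. Then
\[
\Psi_0^{-1}d\Psi_0=\begin{pmatrix}1/2&\lambda^{-1}\\\lambda z^2Q&-1/2\end{pmatrix}\frac{dz}z.
\]
The monodromy $M$ of $\Psi_0$ extends to $\bbC^*$ and has eigenvalues $e^{\pm\pi i\mu}$.

Call a holomorphic $\SL$-valued map $\Psi(z,\lambda)$ \emph{Fuchsian} if it has monodromy $M$, and $z\Psi^{-1}\Psi_z$ is holomorphic at $z=0$ with eigenvalues $\pm\mu/2$ there. Two Fuchsian maps differ by a gauge holomorphic at $z=0$. This is Frobenius theory where $\mu\notin\bbZ$, and it follows for all $\lambda$ by continuity of the Laurent coefficients.

Fuchsian maps exist near every $\lambda_1\in\bbC^*$. To see this, put
\[
\Lambda=\frac{\mu\,(M-\cos\pi\mu\ \id)}{2i\sin\pi\mu},
\]
so that $e^{2\pi i\Lambda}=M$. If $\mu(\lambda_1)$ is not a nonzero integer, then $\Lambda$ is holomorphic at $\lambda_1$ and we take $z^\Lambda$. The same holds at $\lambda_1=1$, where $M=-\id+O(h)$.

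Otherwise choose the branch of $\mu$ with $\mu(\lambda_1)=-l<0$. The zero of $\mu+l$ is simple, since $\lambda_1\ne\pm1$. After a holomorphic conjugation, $\Lambda=\left(\begin{smallmatrix}\mu/2&c\\0&-\mu/2\end{smallmatrix}\right)$, where $c$ has at most a simple pole. Then
\[
z^\Lambda\begin{pmatrix}1&\frac c\mu(z^l-1)\\0&1\end{pmatrix}=\begin{pmatrix}z^{\mu/2}&\frac c\mu(z^{l+\mu/2}-z^{-\mu/2})\\0&z^{-\mu/2}\end{pmatrix}
\]
is holomorphic at $\lambda_1$. It is Fuchsian, as the upper right entry of $z\Psi^{-1}\Psi_z$ is $c(\mu+l)z^l/\mu$.

The gauges between these maps and $\Psi_0$ form a holomorphic cocycle on the product of a $z$-disk with $\{|\lambda|<2\}$. It is trivial by Grauert's theorem. We obtain a Fuchsian map $\Psi$ for $0<|\lambda|<2$, with $\Psi=\Psi_0G$ near $\lambda=0$. We may assume $G(z,0)=\id$.

Let $\hat A$ be the residue of $\Psi^{-1}d\Psi$. The maps $\lambda\hat A$ and $\lambda A$ have the same determinant, with simple zeros, so they are conjugate on $|\lambda|<2$ by Lemma~\ref{lem:cyclic}. At $\lambda=0$ both are nonzero multiples of $E$, so the conjugating map is upper triangular there. After this last gauge Theorem~\ref{thm:krs} applies. None of the gauges has changed the immersion.
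\end{proof}

\section{Solving the monodromy problem}

\subsection{Force diagrams}

\begin{definition}
A \emph{force diagram} on $\Gamma$ assigns a vector $\bF_{v,e}\in\bbR^3$ to each vertex $v$ and each edge or leg $e$ at $v$. The three vectors at a vertex sum to zero and span a plane, and $\bF_{v,a}=-\bF_{v',a}$ for each edge $a=vv'$. We orient the edges and write $\bF_a=\bF_{v,a}$.

A set $I$ of $3g$ edges is \emph{rigid} if
\[
H_1(\Gamma;\bbR^3)\to\bbR^I,\qquad\mathbf Z\mapsto\bigl(\langle\mathbf Z_a,\bF_a\rangle\bigr)_{a\in I}
\]
is an isomorphism.
\end{definition}

Diagrams with the same vectors on the legs differ by cycles. So if $I$ is rigid, the lengths $|\bF_a|$, $a\in I$, are local coordinates on the space of such diagrams.

\subsection{Gluing local systems}\label{sec:local}

Suppose that each edge and leg carries a trace function, and that each $d_a$ has only simple zeros in $\cA_r$. Suppose that Lemma~\ref{lem:pants} provides matrices $X_{v,e}$ at every vertex. These define a local system on each pair of pants. For an edge $a=vv'$, Lemma~\ref{lem:cyclic} gives a map $G_a$ conjugating $-X_{v',a}$ to $X_{v,a}$.

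Away from the zeros of $d_a$, every other such element of $\PGL$ is
\begin{equation}\label{eq:twist}
\exp\Bigl(\frac{\log Y_a}{2\nu}X_{v,a}\Bigr)G_a,\qquad\nu^2=-d_a.
\end{equation}
The \emph{twist} $Y_a$ is a nonvanishing function on the curve $\nu^2=-d_a$, with $Y_a\circ\sigma=1/Y_a$. A choice of twists glues the pants to a $\PGL$-local system on the plumbed surface. If $Y_a$ is holomorphic and equals $1$ at the branch points, then \eqref{eq:twist} is holomorphic there too.

Now let $T_v>0$ on $\bbS^1$ for all $v$. Then the Gram matrix of $X_{v,1},X_{v,2}$ is real and positive definite on $\bbS^1$. There is a unique $U_v(\theta)\in\PGL$ taking their Gram--Schmidt orthonormalization to a given orthonormal pair in $\bbR^3$. It takes all three $X_{v,e}$ to vectors $\hat X_{v,e}(\theta)\in\bbR^3$, so it unitarizes the pair of pants.

In these frames \eqref{eq:twist} takes $-\hat X_{v',a}$ to $\hat X_{v,a}$. So it is a real rotation, composed with a rotation about $\hat X_{v,a}$ through the complex angle $\pm i\log Y_a$ plus a term independent of $Y_a$. Hence the local system is unitary if
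\begin{equation}\label{eq:unitary}
\log|Y_a|=\omega_a\qquad\text{over $\bbS^1$},
\end{equation}
for certain odd real-analytic functions $\omega_a$. All of $G_a$, $U_v$, $\omega_a$ depend smoothly on the traces.

\subsection{The gluing theorem}

\begin{theorem}\label{thm:glue}
Let $\Gamma$ have at least one edge. Let $\bF$ be a force diagram with a rigid set $I$, and with $|\bF_j|=\frac\pi2|w_j|$ on the legs. Give the leg $j$ the trace $x_{w_j}$. Suppose each edge $a$ carries a long capped neck of radius $r$, such that
\begin{enumerate}
\item the neck has type I if $a\in I$, and type II otherwise;
\item $q_a(1)=|\bF_a|^2$;
\item at every vertex, $T_v>0$ on $\bbS^1$ and $T_v\ne0$ on $\cC_r$.
\end{enumerate}
Then there is a complete immersed CMC $1$ surface of genus $g$ with $k$ ends, which are Delaunay ends with weights $w_j$ and forces $\bF_j$.
\end{theorem}

\begin{proof}
\emph{Step 1: separating branch points.} The map $V\mapsto\dot b_i=-V(b_i)$ is onto $\bbC$. So no $b_i$ with $i\geq1$ is locally constant on a hypersurface in the manifold of necks. Perturb the necks of type I within $\{y_\theta=0\}$. Change the diagram accordingly, keeping its legs, and restore (ii) on the other edges by Lemma~\ref{lem:whitham}. Then perturb the necks of type II with $q(1)$ fixed. In this way we arrange that no $d_a$ shares a zero in $\cA_r$ with any other $d_e$. Section~\ref{sec:local} now applies.

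Let $u^0=(u_a^0)$ be the resulting necks, and let $u$ range over a small closed ball about $u^0$. For a large number $L$, put $L_a=L^2$ if $a\in I$, and $L_a=L$ otherwise.

\emph{Step 2: matching traces.} Regard $t=(t_a)$ as a small parameter in $\cW(\cD_r)$. Since $m_a\notin\bbZ$ on $\cC_r$, Lemma~\ref{lem:floquet} applies there. Consider the equations
\[
x_a=-2\cos\pi\tilde m_a\qquad\text{on $\cC_r$}
\]
for the unknowns $(q_a,f_a)$. By Lemma~\ref{lem:tangent} and the implicit function theorem, they have solutions that depend smoothly on $(u,t)$ and are the traces of $u$ at $t=0$. We define $S_a$ and $\tau^{\kappa_a}$ as before, from the zeros of $x_a^2-4$ and from $m_a$. They depend smoothly on $(u,t)$.

Let $t_a=\exp\ell_a$. On $\cC_r$ the monodromy of \eqref{eq:xi} on each pair of pants is irreducible, and has the same traces as the local system of Section~\ref{sec:local}. So the two are conjugate in a unique way. By Lemma~\ref{lem:floquet}, $\chi|_{\cC_r}$ is then the glued local system with twists
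\[
Y_a=H_a\exp(\tilde m_a\ell_a),
\]
for a suitable sign of $\nu$. Here $H_a$ is smooth in $(u,t)$, also at $t=0$.

The double cover of $\cC_r$ is connected and $H_a\circ\sigma=1/H_a$. So $H_a$ has winding number zero, and is $\pm1$ times the exponential of an odd function. Therefore
\begin{equation}\label{eq:Y}
Y_a=\pm\exp(m_a\ell_a+\rho_a),\qquad\rho_a=\rho_a^0(u,t)+(\tilde m_a-m_a)\ell_a,
\end{equation}
with a fixed sign, where $\rho_a^0$ is odd and smooth in $(u,t)$.

\emph{Step 3: matching twists.} Let $\nu_0=(\lambda\prod_{i\ge1}(\lambda-b_i))^{1/2}$, an odd function on $S_a$. Split $\rho_a/\nu_0=\rho_++\rho_-$ into nonnegative and negative powers of $\lambda$. Define $\tau_1$ like $\tau^\kappa$, but with no pole and with $\Re\tau_1=\omega_a-\Re(\nu_0\rho_-)$ on $\partial S_a$. Put
\[
\hat\tau_a=L_a\tau^{\kappa_a}+\tau_1+\nu_0\rho_-.
\]
This is a multivalued holomorphic function over $r\le|\lambda|\le1$, with real part $\omega_a$ on $\partial S_a$. It equals $m_a\ell_a+\rho_a$ over $\cC_r$ exactly when
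\begin{equation}\label{eq:fixed}
\frac{\ell_a}{L_a}=\frac{\tau^{\kappa_a}}{m_a}+\frac{\tau_1-\nu_0\rho_+}{L_am_a}.
\end{equation}
The right side lies in $\cW(\cD_r)$.

Let $\ell_a^0$ be $\tau^{\kappa_a}/m_a$ at $(u^0,0)$. The necks are long, so $\Re\ell_a^0\le-3c$ for some $c>0$. On the ball $\|\ell_a/L_a-\ell_a^0\|\le c$, the spectral radius formula gives $\|t_a\|=O(e^{-cL_a})$. The right side of \eqref{eq:fixed} depends on the $\ell_a/L_a$ only through $t$ and $(\tilde m_a-m_a)\ell_a$. Its Lipschitz constant is thus exponentially small. For $u$ near $u^0$ and $L$ large, it is a contraction of the product of these balls.

So \eqref{eq:fixed} has a solution depending continuously on $u$. As $L\to\infty$, uniformly in $u$, we have $t\to0$, and $\hat\tau_a/L_a$ tends to the function $\tau$ of the neck $u_a$. The convergence holds at the branch points and in $C^1$ on the boundary.

\emph{Step 4: periods and closing conditions.} Let $\bF(u)$ be the diagram near $\bF$ with the same legs and with $|\bF_a(u)|^2=q_a(1)$ for $a\in I$. In defining $U_v$, use the orthonormalization of $\bF_{v,1}(u),\bF_{v,2}(u)$. Take $Y_a=\pm\exp\hat\tau_a$, which satisfies \eqref{eq:unitary}.

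Near $\theta=0$, both $-\hat X_{v',a}$ and $\hat X_{v,a}$ are close to $\bF_a$. Let $\mathcal R_a^0(\theta)$ be the smallest rotation taking the first to the second. The gluing $\mathcal R_a(\theta)$ is $\mathcal R_a^0(\theta)$ followed by a rotation about $\hat X_{v,a}$ through an angle
\[
\vartheta_a(\theta)=\pm\Im\hat\tau_a(e^{i\theta})+O(1).
\]
The term $O(1)$ is continuous in $u$, and bounded with its $\theta$-derivative as $L\to\infty$. Let $\mathbf c_a$ be the sum of $(\partial_\theta\vartheta_a)\hat X_{v,a}/|\hat X_{v,a}|$ and the angular velocity of $\mathcal R_a^0$, both at $\theta=0$.

We impose the following equations on $u$.
\begin{itemize}
\item[(a)] Each $\Im\hat\tau_a(b_i)$ equals a fixed number within $2\pi$ of $L_ap_i(u_a^0)$, chosen so that $Y_a(b_i)=1$.
\item[(b)] Each $\vartheta_a(0)$ equals a fixed element of $2\pi\bbZ$ within $2\pi$ of $\pm L_ay(u_a^0)$.
\item[(c)] $q_a(1)=|\bF_a(u)|^2$ for $a\notin I$.
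\item[(d)] The class of $(\mathbf c_a)$ in $H^1(\Gamma;\bbR^3)$ vanishes.
\end{itemize}
Since $|I|=3g$, there are $\sum(n_a+2)$ equations, as many as unknowns.

Divide (a) and (b) by $L_a$, and (d) by $L^2$. As $L\to\infty$ the system converges uniformly to
\[
p(u_a)=p(u_a^0),\qquad y(u_a)=y(u_a^0),\qquad\text{(c)},\qquad\sum_{a\in I}\pm y_\theta(u_a)\biggl[\frac{\hat X_{v,a}(0)}{|\hat X_{v,a}(0)|}\biggr]=0,
\]
where the bracket is the class of a cochain supported on $a$. This system is solved by $u^0$.

Its derivative at $u^0$ is injective. Indeed, by rigidity the last equation gives $\dot y_\theta=0$ for each $a\in I$. Then $\dot u_a=0$ for $a\in I$ by Lemma~\ref{lem:whitham}. So $\dot\bF=0$, and the same lemma gives $\dot u_a=0$ for $a\notin I$.

The limit system thus has degree $\pm1$ on a small ball about $u^0$. Hence (a)--(d) have a solution for large $L$.

\emph{Step 5: conclusion.} By (a), continuation around any branch point takes $Y_a$ to $1/Y_a$. So $Y_a$ is single-valued on $S_a$ over $r\le|\lambda|\le1$, and equals $1$ at the branch points. The monodromy $\hat\chi$ of the glued local system is therefore holomorphic on this annulus. It is unitary on $\bbS^1$ in the frames $U_v$.

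By (c), $\hat X_{v,e}(0)=\bF_{v,e}(u)$ for all $v,e$. With (b) this gives $\mathcal R_a(0)=\id$. By (d), the product of the $\mathcal R_a$ along any cycle is $\id+O(\theta^2)$. The monodromies of the pants are $\id+h\hat X_{v,e}+O(\theta^4)$. So $\hat\chi=\id+O(\theta^2)$, and in a frame $U_v$ the monodromy around the puncture $j$ is $\id+h\bF_j+O(\theta^3)$.

By \eqref{eq:Y} and \eqref{eq:fixed}, $\hat\chi=C_0\chi C_0^{-1}$ on $\cC_r$ for an invertible matrix $C_0$ over $\cW(\cC_r)$. Birkhoff factorization gives $C_0=C_-C_+$, where $C_+$ is holomorphic and invertible on $\cD_r$, and $C_-$ on $r\le|\lambda|<\infty$. Then
\[
C_+\chi C_+^{-1}=C_-^{-1}\hat\chi C_-
\]
is holomorphic on $0<|\lambda|\le1$. On $\bbS^1$ it preserves an analytic positive definite Hermitian form of determinant $1$. By the Cholesky and Iwasawa decompositions, as in \cite{RS}, this form is $C_1^*C_1$ with $C_1$ holomorphic and invertible on the closed unit disk.

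Proposition~\ref{prop:immersion} now applies with $C=C_1C_+$, scaled to determinant $1$. By \eqref{eq:force} the forces of the ends are the $\bF_j$, after a rotation of $\bbR^3$.
\end{proof}

\section{$k$-noids of any genus}

\subsection{Graphs}

\begin{lemma}\label{lem:graph}
Let $\bF_1,\dots,\bF_k$ be nonzero vectors, not all parallel, with sum zero. For every $g\ge0$ they are the legs of a force diagram with a rigid set, on a graph with first Betti number $g$. If $g\ge1$, we may assume that every edge lies on a cycle and that no vertex has two legs.
\end{lemma}

\begin{proof}
For $g=0$ the empty set is rigid, and we use induction on $k\ge3$. For $k\ge4$ it suffices to find two nonparallel vectors such that the others are not all parallel. We then join their legs at a vertex and replace the two vectors by their sum.

Suppose $\bF_1,\bF_2$ are not parallel but $\bF_3,\dots,\bF_k$ lie on one line. That line contains $\bF_1+\bF_2$, so it contains neither $\bF_1$ nor $\bF_2$. Then the pair $\bF_1,\bF_3$ has the required property.

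For $g=1$ take a cycle of $k$ vertices with one leg at each. Put $\mathbf P_j=\bF_1+\dots+\bF_j$. For a generic point $\mathbf O$, give the $j$th vertex the vectors
\[
\bF_j,\qquad\mathbf O-\mathbf P_j,\qquad\mathbf P_{j-1}-\mathbf O.
\]
The $\mathbf P_j$ are not collinear, so three of the $\mathbf O-\mathbf P_j$ are linearly independent. Their edges form a rigid set.

To raise $g$ by one, replace a vertex by the triangle just constructed on its three vectors, and add the three new edges to $I$. A cycle in the kernel of the rigidity map vanishes after the triangle is contracted. So it is supported on the triangle, and hence is zero.
\end{proof}

\subsection{Pointwise unitarizability}

\begin{lemma}\label{lem:pointwise}
Take a diagram as in Lemma~\ref{lem:graph}, with $|\bF_j|=\frac\pi2|w_j|$. If $g=0$, assume that the $\alpha_{w_j}$ satisfy \eqref{eq:polygon} strictly on $\bbS^1\setminus\{1\}$. Then the edges carry trace functions with $q_a^0$ continuous on $\bbS^1$, such that $q_a^0(1)=|\bF_a|^2$ and $T_v>0$ on $\bbS^1$ for all $v$.
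\end{lemma}

\begin{proof}
Describe a trace function by the continuous function $\hat\alpha=\alpha/|h|$, whose value at $1$ is $\sqrt{q(1)}/\pi$. By \eqref{eq:T} it suffices that, at each vertex, the three $\hat\alpha_e$ satisfy the strict triangle inequalities and $|h|\sum\hat\alpha_e<2$. These conditions imply $\hat\alpha_e>0$ and $\alpha_e<1$. They are open and convex, so by a partition of unity it is enough to solve them at each point of $\bbS^1$.

At $\lambda=1$ the diagram gives the required solution. Let $\lambda\ne1$. If $g\ge1$, take $\alpha_a=\frac12$ on every edge.

If $g=0$, we use induction on $k$. For $k=3$ the conditions are the strict form of \eqref{eq:polygon}. For $k\geq4$ let the legs $1,2$ share a vertex. Let $\delta_0,\delta_1$ be the minima of the left side of \eqref{eq:polygon}, formed from $\alpha_1,\alpha_2$ alone, over even and odd $J$ respectively. Define $\delta_0',\delta_1'$ likewise from $\alpha_3,\dots,\alpha_k$.

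The tuples $(\alpha_1,\alpha_2,\alpha)$ and $(\alpha,\alpha_3,\dots,\alpha_k)$ both satisfy the strict inequalities exactly when
\[
\alpha\in(1-\delta_1,\delta_0)\cap(1-\delta_1',\delta_0').
\]
The first interval lies in $(0,1)$. It is nonempty, because an index on which the two minimizing sets differ contributes $1$ to $\delta_0+\delta_1$, and any other index contributes a positive amount. The same holds for the second interval. The two meet, because the hypothesis says that $\delta_0+\delta_1'>1$ and $\delta_1+\delta_0'>1$.
\end{proof}

\subsection{Constructing the surfaces}

Given weights $w_1,\dots,w_k$, let $\mathcal E$ be the set of $k$-tuples of unit vectors $\be_j$, not all parallel, with $\sum w_j\be_j=0$. It is nonempty exactly when $|w_i|<\sum_{j\ne i}|w_j|$ for all $i$.

A tuple is \emph{realized in genus $g$} if some complete immersed CMC $1$ surface of genus $g$ in $\bbR^3$ has exactly $k$ ends, and these are Delaunay ends with weights $w_j$ and directions $\be_j$.

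\begin{theorem}\label{thm:main}
Let $k\ge3$ and $w_1,\dots,w_k\in(-3,1)\setminus\{0\}$.
\begin{enumerate}
\item For every $g\ge1$, every element of $\mathcal E$ is realized in genus $g$.
\item Suppose that the numbers $\alpha_j=|1-\sqrt{1-sw_j}|$ satisfy \eqref{eq:polygon} strictly for all $0<s\le1$. Then every element of an open dense subset of $\mathcal E$ is realized in genus $0$.
\item If these numbers violate \eqref{eq:polygon} for some $0<s\le1$, then no tuple is realized in genus $0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (iii) is Proposition~\ref{prop:nec}, with $s=-h$. For $g=0$ and $k=3$, the trinoid theorem \cite[Section 7]{RS} and Proposition~\ref{prop:immersion} give a surface, and balancing determines its directions up to rotation.

In the other cases take $(\be_j)\in\mathcal E$, and apply Lemmas~\ref{lem:graph} and~\ref{lem:pointwise} to $\bF_j=\frac\pi2w_j\be_j$. Choose $\epsilon>0$ so that any $q_a$ with $|q_a-q_a^0|<2\epsilon$ still define trace functions with all $T_v>0$ on $\bbS^1$.

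If $g\ge1$, let $\mathcal F$ be the space of diagrams with the given legs. If $g=0$, let it be the space of diagrams whose legs have the given lengths. In the latter case a diagram is determined by its legs, so $\mathcal F$ is an open subset of $\mathcal E$.

In both cases each $|\bF_a|^2$ is an open map on $\mathcal F$. For $g\ge1$ this holds because $a$ lies on a cycle. For $g=0$ it holds because the two triangles of forces adjacent to $a$ are nondegenerate, so their common side can be varied.

Let $\mathcal U\subset\mathcal F$ be any small neighborhood of the given diagram, on which $I$ is rigid and $\bigl||\bF_a|^2-q_a^0(1)\bigr|<\epsilon$ for all $a$.

Treat the edges $a\notin I$ in turn. Pick a diagram in $\mathcal U$, and apply Proposition~\ref{prop:necks} to
\begin{equation}\label{eq:target}
q_a^0-q_a^0(1)+|\bF_a|^2.
\end{equation}
Take the tolerance below $\epsilon$, and so small that the interval $J_a$ meets the range of $|\bF_a|^2$ on $\mathcal U$. Then replace $\mathcal U$ by its nonempty open subset where $|\bF_a|^2\in J_a$.

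Now pick any diagram in the final set $\mathcal U$, and let $R$ be large. For $a\in I$, Proposition~\ref{prop:necks}(i) gives long capped necks of type I approximating \eqref{eq:target}. If the tolerance is small, their values $q_a(1)$ determine a diagram $\bF\in\mathcal U$. When $g=0$ there are no such edges, and $\bF$ is the diagram picked.

For $a\notin I$, Proposition~\ref{prop:necks}(ii) gives long capped necks of type II with $q_a(1)=|\bF_a|^2$. The $T_v$ are holomorphic on $\bbC^*$ and positive on $\bbS^1$. So for some $r\in\mathcal I_R$ they have no zeros on $\cC_r$.

Theorem~\ref{thm:glue} now gives a surface whose forces are the legs of $\bF$. For $g\ge1$ these are the prescribed ones, which proves (i). For $g=0$ we have realized every point of a nonempty open subset of an arbitrary neighborhood of $(\be_j)$, which proves (ii).
\end{proof}

\begin{remark}
The surfaces are only claimed to be immersed. Their conformal types are nearly degenerate and are not prescribed. The theorem leaves open the cases of equality in \eqref{eq:polygon}, parallel directions, a nowhere dense set of directions in genus zero, and the resonant weights $w=1$ and $w\le-3$.
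\end{remark}

\end{document}
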